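\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\w}{\mathbf{w}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fmsf}{\mathrm{FMSF}}
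\newcommand{\wmsf}{\mathrm{WMSF}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\ptwo}{p_{2\to2}}
\newcommand{\gn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Skewed spanning forests and heavy-cluster nonuniqueness]{Skewed maximal spanning forests and the existence of the heavy-cluster nonuniqueness phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a closed, transitive, nonunimodular group of automorphisms of a graph $G$. Chatterjee, Chen, and Terlov proved that the small-$\beta$ limit of the $\beta$-skewed wired maximal spanning forest is the Free Minimal Spanning Forest exactly when the heaviness threshold $p_h$ of Bernoulli percolation equals the uniqueness threshold $p_u$. We prove that this happens if and only if $\Gamma$ is amenable. More precisely, for nonamenable $\Gamma$ we show that $p_h=p_t<\ptwo\le p_u$, where $p_t$ is the tiltability threshold and $\ptwo$ is the $\ell^2$ boundedness threshold. This proves a conjecture of Hutchcroft and of Terlov and Tim\'ar for transitive nonunimodular actions. As an application, the product of the grandparent graph and the $k$-regular tree has $p_h<p_u$ for all $k\ge3$, which was known for $k\ge18$.
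\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite graph, and let $\Gamma$ be a closed subgroup of $\Aut(G)$ that is transitive on $V$. The Haar measures of the vertex stabilizers define a weight function $\w$ on $V$, which is nonconstant precisely when $\Gamma$ is nonunimodular. In that case an infinite percolation cluster may have finite total weight, and Bernoulli bond percolation has three natural thresholds $p_c\le p_h\le p_u$. They mark the appearance of infinite clusters, the appearance of clusters of infinite weight, and the onset of uniqueness \cite{HPS99,Tim06}.

Hutchcroft \cite{Hut20} proved that $p_c<p_h$ for every nonunimodular $\Gamma$, and the conjecture of Benjamini and Schramm that $p_c<p_u$ on every nonamenable quasi-transitive graph was recently proved in \cite{OAIb}. Neither result decides whether $p_h<p_u$. Equality holds when $\Gamma$ is amenable \cite{Tim06,TT25}, and the converse was conjectured in \cite{Hut20,TT25}. We prove this converse and use it to determine when two invariant spanning forests coincide.

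\subsection{Skewed forests and heavy clusters}
Give the edges independent $\mathrm{Uniform}[0,1]$ labels $U_e$, and let $\w(e)$ be the smaller of the weights of the endpoints of $e$. For $\beta\ge0$, assign to $e$ the score $\w(e)^\beta(1-U_e)$. The \textbf{$\beta$-skewed free maximal spanning forest} $\fF_\beta$ of Chatterjee, Chen, and Terlov \cite{CCT26} consists of the edges that do not have the least score on any cycle. The \textbf{wired} forest $\fW_\beta$ consists of the edges of $\fF_\beta$ that do not have the least score on any bi-infinite simple path. At $\beta=0$ these are the minimal spanning forests $\fmsf$ and $\wmsf$ \cite{LPS06}. Comparing weights first, and using the labels only to break ties, gives the forests $\mathrm{FMaxSF}$ and $\mathrm{WMaxSF}$ (see \cite{CTT22}).

For nonunimodular $\Gamma$, it is shown in \cite[Theorems 3.2 and 3.10]{CCT26} that $\fW_\beta$ converges a.s.\ as $\beta\searrow0$ to a forest $\fW_{0+}$, that $\wmsf\subsetneq\fW_{0+}\subseteq\fmsf$, and that
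\begin{equation}\label{eq:CCT}
\fW_{0+}=\fmsf\ \text{ a.s.}\qquad\Longleftrightarrow\qquad p_h=p_u .
\end{equation}
This criterion is hard to apply, because $p_h<p_u$ has been available only in special cases. Even for the main example of \cite{CCT26}, the product of the grandparent graph with a regular tree, the inequality is obtained there only when the tree has degree at least $18$. Our Theorem~\ref{thm:forest} replaces the right side of \eqref{eq:CCT} by the amenability of $\Gamma$.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and lists the known results that we use. Section~\ref{sec:main} contains the main results, their relation to earlier work, and an outline of the argument. In Section~\ref{sec:exp} we show that large sets are likely to be connected to much greater heights. In Section~\ref{sec:half} we deduce a half-space estimate at the tiltability threshold, and in Section~\ref{sec:bdd} we prove that the two-point function is a bounded operator there. Section~\ref{sec:char} identifies this threshold with $p_h$ and completes the proofs.

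\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a simple graph as above, $d$ is its degree, and $o$ is a fixed vertex. Unless stated otherwise, $\Gamma$ is nonunimodular. The \textbf{weight} of a vertex is $\w(x):=|\Gamma_xo|/|\Gamma_ox|$, where $\Gamma_x$ is the stabilizer of $x$, and $\w(A):=\sum_{x\in A}\w(x)$. A set is \textbf{heavy} if its weight is infinite and \textbf{light} otherwise.

The \textbf{height} of a vertex is $h(x):=\log\w(x)$. Differences of heights are $\Gamma$-invariant, and $h(V)$ is a countable subgroup of $\bR$, possibly dense. Let $\ell>0$ be the largest height difference across an edge. Every vertex $x$ has a neighbor of height $h(x)+\ell$, which we call an \textbf{upper neighbor}. The height $h(e)$ of an edge is the smaller of the heights of its endpoints. We write $V_{[s,t)}$, $E_{[s,t)}$, $E_{<t}$, and so on, for the vertices and edges with heights in the indicated range. Note that both endpoints of an edge of $E_{<t}$ have height less than $t+\ell$.

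A \textbf{kernel} is a function $f:V^2\to[0,\infty]$ that is invariant under the diagonal action of $\Gamma$. Kernels are multiplied as matrices, $f^*$ is the transpose, and $\|f\|$ is the operator norm on $\ell^2(V)$. Put
\[
|f|_\lambda:=\sum_{x\in V}f(o,x)e^{\lambda h(x)},\qquad |f|:=|f|_{1/2}.
\]
The Mass Transport Principle \cite{BLPS99} says that $\sum_xf(o,x)=\sum_xf(x,o)\w(x)$. We use it in the form of the first of the relations
\begin{equation}\label{eq:mtp}
|f^*|_\lambda=|f|_{1-\lambda},\qquad |fg|_\lambda=|f|_\lambda|g|_\lambda,\qquad \|f\|\le|f|.
\end{equation}
The second follows from invariance, and the third is the Schur test with the function $e^{h/2}$. We write $\Lambda(x,y)$ for the indicator that $y$ is an upper neighbor of $x$.

Let $\pr_p$ denote Bernoulli$(p)$ bond percolation and let $T_p(x,y):=\pr_p(x\lr y)$. A connection \textbf{in} a set of edges or vertices is an open path that uses only that set. The thresholds $p_c$, $p_h$ and $p_u$ are the infima of the $p$ for which there is a.s.\ an infinite cluster, a heavy cluster, and a unique infinite cluster, respectively. The \textbf{tiltability threshold} \cite{Hut20} and the \textbf{$\ell^2$ boundedness threshold} \cite{Hut19a} are
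\[
p_t:=\sup\{p:|T_p|<\infty\},\qquad \ptwo:=\sup\{p:\|T_p\|<\infty\}.
\]
If $p<p_t$, then a.s.\ each cluster is light and has finitely many vertices above any given height. One always has $p_t\le p_h\le p_u$ and $p_t\le\ptwo\le p_u$; see \cite[Section 1.1]{HP24}.

We use freely the Harris and BK inequalities, Russo's formula \cite{Gri99}, and the tree-graph inequality \cite{AN84}
\begin{equation}\label{eq:tree}
\pr(x\lr u,\ x\lr v)\le\sum_y\pr(x\lr y)\,\pr(y\lr u)\,\pr(y\lr v),
\end{equation}
all of which hold in every subgraph of $G$. We also rely on two deeper results.

\begin{thm}[\cite{Hut20}]\label{thm:Hut}
If $\Gamma$ is nonunimodular, then $p_c<p_t$.
\end{thm}

\begin{thm}[Kozma--Nitzan inequality]\label{thm:KN}
Consider independent bond percolation on a finite graph with arbitrary edge probabilities in $[0,1]$. For all vertices $x,b$ and every nonempty set of vertices $A$,
\[
\pr(x\lr b)\ge\pr(x\lr A)\min_{a\in A}\pr(a\lr b).
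\]
\end{thm}

Theorem~\ref{thm:KN} was conjectured in \cite{KN24} and proved in \cite{Ant26,OAIa}. Complete expositions are given in \cite{BR26} and \cite[Theorem 1]{Gou26}. We need it in the following form.

\begin{cor}\label{cor:KN}
Consider Bernoulli$(p)$ percolation on a subgraph of $G$ and write $K(x)$ for the cluster of $x$. For nonempty $A,A'\subseteq V$ and $g:V\to[0,\infty)$,
\begin{align}
\pr(x\lr A')&\ge\pr(x\lr A)\inf_{a\in A}\pr(a\lr A'),\label{eq:KN1}\\
\E\sum_{y\in K(x)}g(y)&\ge\pr(x\lr A)\inf_{a\in A}\E\sum_{y\in K(a)}g(y).\label{eq:KN2}
\end{align}
\end{cor}
\begin{proof}
By monotone convergence we may assume first that $A$ is finite, and then that the subgraph is finite. Add a new vertex $b$; this can only increase $\pr(x\lr A)$. For \eqref{eq:KN1}, join $b$ to each vertex of $A'$ by an edge that is always open. For \eqref{eq:KN2}, join $b$ to each $y$ by an edge that is open with probability $\eps g(y)$, so that $\pr(a\lr b)=\eps\,\E\sum_{y\in K(a)}g(y)+O(\eps^2)$. Apply Theorem~\ref{thm:KN}, and in the second case let $\eps\to0$.
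\end{proof}

\section{Main results}\label{sec:main}

\subsection{The small-$\beta$ limit of the wired forest}
Our first result shows that whether $\fW_{0+}$ equals $\fmsf$ depends on the group alone.

\begin{thm}\label{thm:forest}
Let $G$ be a connected locally finite graph and let $\Gamma$ be a closed nonunimodular subgroup of $\Aut(G)$ that acts transitively on $G$. Then
\[
\fW_{0+}=\fmsf\ \text{ a.s.}\qquad\text{if and only if}\qquad\Gamma\text{ is amenable.}
\]
If $\Gamma$ is nonamenable, then $\wmsf\subsetneq\fW_{0+}\subsetneq\fmsf$ a.s.
\end{thm}

Let $\bT_k$ be the $k$-regular tree. The \textbf{grandparent graph} $\mathrm{GP}(2)$ is obtained from $\bT_3$ by fixing an end and joining each vertex to the vertex two steps closer to that end. The next statement was proved for $k\ge18$ in \cite[Theorem 3.9 and Observation 3.6]{CCT26}, where the range $k\ge3$ was predicted. That range is optimal, since the group is amenable for $k=2$.

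\begin{cor}\label{cor:prod}
Let $G$ be the Cartesian product of $\mathrm{GP}(2)$ and $\bT_k$, where $k\ge3$, and let $\Gamma=\Aut(G)$. Then $p_h<p_u$, although $\mathrm{FMaxSF}=\mathrm{WMaxSF}$ a.s. Moreover, as $\beta\searrow0$ the forest $\fF_\beta$ converges to $\fW_{0+}$, which a.s.\ differs from $\fmsf$.
\end{cor}

\subsection{Existence of the heavy-cluster nonuniqueness phase}
In view of \eqref{eq:CCT}, Theorem~\ref{thm:forest} is equivalent to the transitive nonunimodular case of the following conjecture.

\begin{conj}[{\cite[Conjecture 8.5]{Hut20}, \cite[Conjecture 6.2]{TT25}}]\label{conj}
We have $p_h<p_u$ if and only if $\Gamma$ is nonamenable.
\end{conj}

Hutchcroft's formulation asks for a finite union of level sets of $h$ that induces a nonamenable graph; the two conditions are equivalent by \cite[Theorem 1.4]{TT25} and \cite[Theorem 3.9]{BLPS99}. Together with \cite[Corollary 5.8]{Tim06}, this equivalence gives $p_h=p_u$ for amenable $\Gamma$. In the other direction, the best general result that we know of is \cite[Theorem 1.7]{TT25}: for nonamenable $\Gamma$, some $\Gamma$-invariant graph on $V$ that is quasi-isometric to $G$ has $p_h<p_u$. Individual examples appear in \cite[Section 8]{Hut20} and \cite{CCT26}. We prove the inequality for $G$ itself, and in a stronger form.

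\begin{thm}\label{thm:main}
Let $G$ be a connected locally finite graph and let $\Gamma$ be a closed, nonunimodular, nonamenable subgroup of $\Aut(G)$ that acts transitively on $G$. Then
\[
p_h=p_t<\ptwo\le p_u .
\]
Moreover, $\pr_{p_h}(o\lr V_{[t,\infty)})\le e^{-t/2}$ for every $t\ge0$.
\end{thm}

The last assertion is a quantitative form of the absence of heavy clusters at $p_h$, which is due to Terlov and Tim\'ar \cite[Theorem 1.8]{TT25}. Nonamenability is needed both for the equality and for the strict inequality: a regular tree with the stabilizer of an end has $p_t=\ptwo<p_h=1$ \cite[Section 8.1]{Hut20}.

For unimodular $\Gamma$ we have $p_h=p_c$, and Conjecture~\ref{conj} is the Benjamini--Schramm conjecture, now a theorem \cite{OAIb}. Thus Conjecture~\ref{conj} holds for every transitive $\Gamma$. Our proofs do not use \cite{OAIb}. We do not treat quasi-transitive actions.

We now outline the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:KN} shows that at $p_t$ a cluster climbs a height $t$ with probability at most $e^{-t/2}$. Nonamenability implies that a set of $M$ vertices is likely to climb a height $(1+\eta)\log M-O(1)$, for some $\eta>0$. Hence the number of vertices at which a cluster leaves a lower half-space has a finite moment of some order greater than $1/2$, and we improve this to a finite mean. We may then restrict attention to upward crossings with a single exit. These satisfy a renewal inequality whose step kernel $I$ has $|I|\le1$, and nonamenability makes the $\ell^2$ spectral radius of $I$ strictly less than $1$. This gives $p_t<\ptwo$. Finally, $\ell^2$ boundedness gives a mean-field differential inequality in slabs, which forces heavy clusters to exist above $p_t$.

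Several ingredients are adapted from earlier work. The tilted sums $|\cdot|_\lambda$ and the emphasis on half-spaces come from \cite{Hut20}. The decomposition into irreducible crossings goes back to Kesten \cite{Kes63} and was used for subcritical percolation in \cite{CCC91}. We pass from crossings to arbitrary paths by a form of the Hammersley--Welsh argument \cite{HW62}, which was brought to the nonunimodular setting in \cite{Hut19b,HP24}. Section~\ref{sec:char} uses the differential inequality of Aizenman and Newman \cite{AN84} and the sharpness argument of Duminil-Copin and Tassion \cite{DCT16}, in randomly shifted slabs like those of \cite{Tim06}. Theorem~\ref{thm:KN} is used in \cite{JLS26} to bound subcritical point-to-plane connection probabilities, which is close in spirit to Lemma~\ref{lem:height}.

\section{Expansion of upward connections}\label{sec:exp}

From now until the end of the proof of Theorem~\ref{thm:main}, $\Gamma$ is nonunimodular and nonamenable. Using Theorem~\ref{thm:Hut}, fix $p_0\in(p_c,p_t)$. In Sections~\ref{sec:exp}--\ref{sec:bdd}, the letters $c$ and $C$ denote positive finite constants that do not depend on $p\in[p_0,p_t)$. Let $K_t(x)$ be the cluster of $x$ in $E_{<t}$, and let
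\[
N_t:=|K_t(o)\cap V_{[t,\infty)}|
\]
be the number of \textbf{exits} of $K_t(o)$. The goal of this section is the moment bound on $N_t$ in Proposition~\ref{prop:frac}.

\begin{lem}\label{lem:height}
For $p\le p_t$ and $t\in\bR$ we have $\pi_p(t):=\pr_p(o\lr V_{[t,\infty)})\le e^{-t/2}$. In particular, $p_t<1$.
\end{lem}
\begin{proof}
We may assume that $t>0$. By \eqref{eq:KN1} with $A=V_{[s,\infty)}$ and $A'=V_{[s+t,\infty)}$, we have $\pi_p(s+t)\ge\pi_p(s)\pi_p(t)$. For $p<p_t$ it follows that $\pi_p(t)^n\le\pi_p(nt)\le|T_p|e^{-nt/2}$ for all $n$, which gives the bound. It extends to $p_t$ because $\pi_p(t)$ is left-continuous in $p$. Finally, $p_t\le\pi_{p_t}(\ell)<1$.
\end{proof}

The next lemma is the only place where we use nonamenability directly.

\begin{lem}\label{lem:spread}
There is $r_0\in\bN$ with the following properties, where $r:=2(r_0+1)\ell$.
\begin{enumerate}
\item Infinitely many vertices of height $0$ can be joined to $o$ by a path in $V_{[-r_0\ell,r_0\ell]}$.
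\item For every $\eps>0$ there are $m\in\bN$ and a bounded nonzero kernel $F$ with $\|F\|\le\eps|F|<\infty$ such that, whenever $F(x,y)>0$, we have $h(y)=h(x)+r$ and there is a simple path from $x$ to $y$ of length at most $m$ with all interior vertices in $V_{(h(x),h(y))}$.
\end{enumerate}
\end{lem}
\begin{proof}
The kernel $\Gamma'$ of the homomorphism $\gamma\mapsto h(\gamma o)$ is an open normal subgroup with abelian quotient, so it is nonamenable. It is the increasing union of the open subgroups generated by $\{\gamma\in\Gamma':\mathrm{dist}(o,\gamma o)\le n\}$. Hence one of these subgroups, say $\Gamma''$ with $n=r_0$, is nonamenable.

Let $G'$ be the graph on $V$ that joins distinct vertices of equal height at distance at most $r_0$ in $G$. The group $\Gamma''$ acts transitively, with compact stabilizers, on the component of $o$ in $G'$. Its image in the automorphism group of that component is therefore closed and nonamenable. A closed transitive group of automorphisms of an amenable graph is amenable \cite[Corollary 1]{SW90}, so the component is a nonamenable graph. In particular it is infinite, which gives (1).

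By Cheeger's inequality \cite[Theorem 6.7]{LP16}, the adjacency kernel $W$ of $G'$ has norm less than the degree of $G'$, that is, $\|W\|<|W|$. Let $F:=\Lambda^{r_0+1}W^n\Lambda^{r_0+1}$. By \eqref{eq:mtp}, $\|F\|\le(\|W\|/|W|)^n|F|$, which is at most $\eps|F|$ for large $n$. If $F(x,y)>0$, replace each step of $W$ by a geodesic of $G$ and erase loops to obtain the required path.
\end{proof}

We next record that clusters spread downward at $p_0$. For $s>0$ let $D_s(v)$ be the set of edges of $E_{<h(v)}$ that have an endpoint of height greater than $h(v)-s$. Let $Z_s(v)$ be the set of vertices of height at most $h(v)-s$ that are connected to $v$ in $D_s(v)$. All vertices of $Z_s(v)$ and all edges of $D_s(v)$ have height greater than $h(v)-s-\ell$.

\begin{lem}\label{lem:down}
The probability $\theta:=\pr_{p_0}(h\text{ is unbounded below on }K_0(o))$ is positive. For every $M$,
\[
\liminf_{s\to\infty}\pr_{p_0}(|Z_s(o)|\ge M)\ge\theta .
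\]
\end{lem}
\begin{proof}
Since $p_c<p_0<p_t$, infinite clusters exist, and each has finitely many vertices above any given height. So with positive probability $o$ is a highest vertex of an infinite cluster, and then $K_\ell(o)$ is infinite. If $o'$ is an upper neighbor of $o$, Harris' inequality shows that $K_\ell(o')$ is infinite with positive probability. This cluster is distributed as a translate of $K_0(o)$, so $\theta>0$.

Clearly $\pr_{p_0}(Z_s(o)\ne\emptyset)\ge\theta$. Condition on the edges of $D_s(o)$ and suppose that $1\le|Z_s(o)|<M$. With probability at least $(1-p_0)^{dM}$, all edges outside $D_s(o)$ that touch $Z_s(o)$ are closed, and then the infimum of $h$ on $K_0(o)$ lies in $[-s-\ell,-s]$. The probability of the last event tends to $0$ as $s\to\infty$. Hence so does $\pr_{p_0}(1\le|Z_s(o)|<M)$.
\end{proof}

\begin{lem}\label{lem:double}
There are $L>\log2$ and $C<\infty$ with the following property. For every $t\in\bR$ and every finite nonempty $A\subseteq V_{[t,t+\ell)}$ there is a finite random set $A^+\subseteq V_{[t+L,t+L+\ell)}$, determined by the edges of $E_{[t,t+L)}$, such that each vertex of $A^+$ is connected to $A$ in $E_{[t,t+L)}$ and
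\[
\pr_{p_0}\bigl(\w(A^+)<2\w(A)\bigr)\le C/|A| .
\]
\end{lem}
\begin{proof}
Choose $\eps>0$ with $p_0^2\theta/(8d^2\eps^2)\ge4$, and take $F$ and $m$ from Lemma~\ref{lem:spread}. Let $A'\subseteq V_{[t+r,t+r+\ell)}$ be the set of $x$ such that $F(a,x)>0$ for some $a\in A$. Then
\[
|F|\,\w(A)=\sum_{a\in A,\,x\in A'}\w(a)^{1/2}F(a,x)\w(x)^{1/2}\le\|F\|\,\w(A)^{1/2}\w(A')^{1/2},
\]
so $\w(A')\ge\eps^{-2}\w(A)$. For each $x\in A'$ fix a path $\eta_x$ from $x$ to $A$ in $V_{[t,h(x)]}$ of length at most $m$.

Put $\delta:=p_0^m/|\Ball(o,2m)|$. Let $\mathcal G(v)$ be the event that $|Z_s(v)|\ge1/\delta$ and that each vertex of $Z_s(v)$ is joined to $v$ by an open path in $D_s(v)$ of length at most $n$. The set $Z_s(v)$ is a.s.\ finite, so by Lemma~\ref{lem:down} we can fix $s\ge1$ and then $n$ such that $\pr_{p_0}(\mathcal G(v))\ge\theta/2$. Define the kernel
\[
q(v,x):=\E_{p_0}\Bigl[\frac{\one\{x\in Z_s(v)\}}{|Z_s(v)|};\ \mathcal G(v)\Bigr].
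\]
By \eqref{eq:mtp}, $\sum_v\w(v)q(v,x)=\w(x)|q|_0\ge\theta\w(x)/2$ for every $x$.

Set $L:=r+s+2\ell$, and consider a vertex $v$ with $q(v,x)>0$ for some $x\in A'$. Then $h(v)\in[t+L-2\ell,t+L)$, and $D_s(v)\subseteq E_{[t,t+L)}$ because $r\ge\ell$. Condition on the edges of $D_s(v)$, suppose that $\mathcal G(v)$ holds, and let $Y:=|Z_s(v)\cap A'|$. The paths $\eta_x$ with $x\in Z_s(v)\cap A'$ have no vertex above height $h(v)-s$, so they use no edge of $D_s(v)$. At least $Y/|\Ball(o,2m)|$ of them are pairwise disjoint. Hence one of them is open with conditional probability at least
\[
1-e^{-\delta Y}\ge\tfrac12\min\{1,\delta Y\}\ge\frac{Y}{2|Z_s(v)|}.
\]
Thus $v$ is joined to $A$ by an open path in $E_{[t,t+L)}$ of length at most $n+m$ with probability at least $\frac12\sum_{x\in A'}q(v,x)$.

Let $A^+$ be the set of vertices of $V_{[t+L,t+L+\ell)}$ that are joined to $A$ by an open path in $E_{[t,t+L)}$ of length at most $n+m+2$. From each $v$ as above, one or two steps to upper neighbors lead within $E_{[t,t+L)}$ to a vertex $v^+\in V_{[t+L,t+L+\ell)}$. Each vertex arises as $v^+$ for at most $2d^2$ choices of $v$. By Harris' inequality,
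\[
\E_{p_0}\w(A^+)\ge\frac{p_0^2}{2d^2}\cdot\frac12\sum_{x\in A'}\sum_v\w(v)q(v,x)\ge\frac{p_0^2\theta}{8d^2}\,\w(A')\ge4\w(A).
\]
Finally, $\w(A^+)$ is a sum of at most $C|A|$ random variables. Each is bounded by $e^{t+L+\ell}$ and is independent of all but $C$ of the others. So its variance is at most $C|A|e^{2t}$, while $\w(A)\ge|A|e^t$. Chebyshev's inequality completes the proof.
\end{proof}

\begin{prop}\label{prop:frac}
There is $\alpha\in(1/2,1)$ such that $\E_p[N_t^\alpha]\le Ce^{-t/2}$ for all $p\in[p_0,p_t)$ and $t>-\ell$.
\end{prop}
\begin{proof}
Let $L':=L-\log2>0$, and let $A_0\subseteq V_{[t,t+\ell)}$ have $M$ elements. At parameter $p_0$, define $A_{j+1}:=A_j^+$ by applying Lemma~\ref{lem:double} at height $t+jL$, and stop if $\w(A_{j+1})<2\w(A_j)$. Different steps use disjoint sets of edges. If the first $j$ steps succeed, then $\w(A_j)\ge2^jMe^t$, and so $|A_j|\ge Me^{-\ell-jL'}$. Summing a geometric series, we see that one of the first $k$ steps fails with probability at most $C_1e^{kL'}/M$, for a constant $C_1$.

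For $M\ge2C_1$ take $k:=\lfloor\log(M/2C_1)/L'\rfloor$. Then $A_0$ is connected to $V_{[t+kL,\infty)}$ in $E_{[t,\infty)}$ with probability at least $1/2$. By monotonicity the same holds for all $p\ge p_0$.

For $t>-\ell$ the exits of $K_t(o)$ lie in $V_{[t,t+\ell)}$, and they are determined by the edges of $E_{<t}$. Therefore Lemma~\ref{lem:height} gives
\[
\pr_p(N_t\ge M)\le2\pi_p(t+kL)\le Ce^{-t/2}M^{-L/(2L')}.
\]
The final bound also holds for $1\le M<2C_1$, since $\pr_p(N_t\ge1)\le\pi_p(t)$. As $L>L'$, any $\alpha$ with $1/2<\alpha<\min\{1,L/(2L')\}$ works.
\end{proof}

\section{A half-space estimate at $p_t$}\label{sec:half}

For $s\in\bR$ define the kernel
\[
H_s(x,y):=\pr_p\bigl(x\lr y\text{ in }E_{<h(x)+s}\bigr),
\]
and let $\nu(t):=\E_pN_t$. An exit $v$ of $K_t(o)$ is connected to $o$ in $E_{<h(v)}$. So for all $t\in\bR$ and $\mu\ge0$,
\begin{equation}\label{eq:nu}
\nu(t)\le e^{-\mu t}\sum_vH_0(v,o)e^{\mu h(v)}=e^{-\mu t}|H_0|_{1-\mu}.
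\end{equation}

\begin{prop}\label{prop:half}
For every $\lambda>1/2$ we have $\sup_{p\in[p_0,p_t)}|H_\ell|_\lambda<\infty$.
\end{prop}
\begin{proof}
The function $H_\ell(o,\cdot)$ is supported below height $2\ell$, so it suffices to treat $\lambda$ close to $1/2$. Let $\alpha$ be as in Proposition~\ref{prop:frac}. Since $\alpha>1/2$, we can fix $\kappa\in(0,1)$ with
\begin{equation}\label{eq:kappa}
(3+\kappa)(1-\alpha)<2-\alpha .
\end{equation}
Let $\mu\in(\frac1{2+\kappa},\frac12)$ and $\lambda:=1-\mu$; constants may depend on $\mu$. For $p\in[p_0,p_t)$ put
\[
X:=|H_0|_\lambda,\qquad \cM_q:=\int_{-\ell}^\infty e^{\mu t}\,\E_p[N_t^q]\,dt .
\]
We have $1\le X\le e^{(\lambda-1/2)\ell}|T_p|<\infty$. Also $\cM_\alpha\le C$ by Proposition~\ref{prop:frac}.

\textbf{Step 1: $X\le C\cM_1$.} Suppose that $H_0(v,o)>0$, so that $h(v)>-\ell$, and let $v'$ be an upper neighbor of $v$. For $t\in(h(v),h(v)+\ell]$, the vertex $v'$ is an exit of $K_t(o)$ with probability at least $pH_0(v,o)$. Each $v'$ arises from at most $d$ vertices $v$. Hence
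\[
\cM_1\ge\frac{p\ell}{d}\sum_vH_0(v,o)e^{\mu h(v)}=\frac{p\ell}{d}X .
\]

\textbf{Step 2: two bounds on $|H_s|_\lambda$ for $s\ge0$.} Apply \eqref{eq:KN2} in $E_{<0}$ with $x=o$, $g=e^{\lambda h}$ and $A=V_{(-s-\ell,-s]}$. By Lemma~\ref{lem:down}, $o$ is connected to $A$ in $E_{<0}$ with probability at least $\theta$. For $a\in A$,
\[
\E_p\sum_{y\in K_0(a)}e^{\lambda h(y)}=e^{\lambda h(a)}|H_{-h(a)}|_\lambda\ge e^{-\lambda(s+\ell)}|H_s|_\lambda .
\]
Therefore
\begin{equation}\label{eq:lin}
|H_s|_\lambda\le CXe^{\lambda s}.
\end{equation}
Next, split a simple open path from $o$ to $y$ in $E_{<s}$ at a highest vertex $v$. The BK inequality gives $H_s(o,y)\le\sum_{v:\,h(v)<s+\ell}H_\ell(v,o)H_\ell(v,y)$. Since $\lambda>\mu$, it follows from \eqref{eq:mtp} and \eqref{eq:lin} that
\begin{equation}\label{eq:quad}
|H_s|_\lambda\le|H_\ell|_\lambda\,e^{(\lambda-\mu)(s+\ell)}\sum_vH_\ell(v,o)e^{\mu h(v)}
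=e^{(\lambda-\mu)(s+\ell)}|H_\ell|_\lambda^2\le CX^2e^{(\lambda-\mu)s}.
\end{equation}
A weighted geometric mean of \eqref{eq:lin} and \eqref{eq:quad} yields
\begin{equation}\label{eq:interp}
|H_s|_\lambda\le CX^{1+\kappa}e^{(\lambda-\kappa\mu)s}.
\end{equation}
This also holds for $-\ell<s<0$, where $|H_s|_\lambda\le X$.

\textbf{Step 3: $\cM_2\le CX^{3+\kappa}$.} By \eqref{eq:tree} in $E_{<t}$,
\[
\E_p[N_t^2]\le\sum_yH_{t-h(y)}(y,o)\,\nu(t-h(y))^2 .
\]
For $t>-\ell$, only vertices with $t-h(y)>-\ell$ contribute. Substitute $s=t-h(y)$ and use \eqref{eq:mtp}, \eqref{eq:nu} and \eqref{eq:interp} to get
\[
\cM_2\le\int_{-\ell}^\infty e^{\mu s}\nu(s)^2\,|H_s|_\lambda\,ds\le CX^{3+\kappa}\int_{-\ell}^\infty e^{(1-(2+\kappa)\mu)s}\,ds .
\]
The last integral is finite by the choice of $\mu$.

\textbf{Step 4: conclusion.} By H\"older's inequality,
\[
X\le C\cM_1\le C\cM_\alpha^{1/(2-\alpha)}\cM_2^{(1-\alpha)/(2-\alpha)}\le CX^{(3+\kappa)(1-\alpha)/(2-\alpha)}.
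\]
The exponent is less than $1$ by \eqref{eq:kappa}, and $X$ is finite, so $X\le C$. Now apply \eqref{eq:lin} with $s=\ell$.
\end{proof}

\section{Boundedness of the two-point function at $p_t$}\label{sec:bdd}

In this section we prove that $p_t<\ptwo$. For a kernel $f$ and $t\in h(V)$, let $f^{(t)}(x,y):=f(x,y)\one\{h(y)-h(x)=t\}$, and define
\[
\gn{f}:=\sum_{t\in h(V)}\|f^{(t)}\| .
\]
This quantity is monotone, countably subadditive, submultiplicative, and continuous under increasing limits. It satisfies $\gn{f^*}=\gn f$ and $\|f\|\le\gn f\le|f|$. We will bound $\gn{\cdot}$ for three successively larger classes of connections. Throughout, $p\in[p_0,p_t)$.

For $h(x)<h(y)$, let $\cJ(x,y)$ be the event that the cluster of $x$ in $E_{[h(x),h(y))}$ contains $y$ and contains no other vertex of height at least $h(y)$. Call $z$ a \textbf{break point} for $(x,y)$ if $h(x)<h(z)<h(y)$, the event $\cJ(x,z)$ holds, and $z\lr y$ in $E_{[h(z),h(y))}$. Let $\cI(x,y)$ be the event that $\cJ(x,y)$ holds and $(x,y)$ has no break point. Both events are determined by the edges of $E_{[h(x),h(y))}$. Let $J(x,y)$ and $I(x,y)$ be their probabilities, taken to be $0$ when $h(x)\ge h(y)$.

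A \textbf{chain} from $x$ to $y$ is a sequence $x=x_0,\dots,x_k=y$ with $k\ge1$ and strictly increasing heights such that $\cI(x_{j-1},x_j)$ holds for every $j$. These $k$ events depend on disjoint sets of edges, so $I^k(x,y)$ is the expected number of chains with $k$ steps.

\begin{lem}\label{lem:chain}
There is at most one chain from $x$ to $y$, and on $\cJ(x,y)$ there is a.s.\ exactly one. Consequently $J\le\sum_{k\ge1}I^k\le T_p$ and $|I|<1$.
\end{lem}
\begin{proof}
Suppose that $\cJ(x,y)$ holds. If there is no break point, then $(x,y)$ is a chain. Otherwise let $x_1$ be a lowest break point; it exists because the cluster of $x$ has finitely many vertices above $h(x)$. Any break point for $(x,x_1)$ would be a lower break point for $(x,y)$, so $\cI(x,x_1)$ holds. The cluster of $x_1$ in $E_{[h(x_1),h(y))}$ contains $y$ and is contained in the cluster of $x$ in $E_{[h(x),h(y))}$, so $\cJ(x_1,y)$ holds. Repeat the argument from $x_1$. The heights strictly increase, so the process stops and produces a chain.

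Now let $(x_j)$ and $(x_j')$ be two chains from $x$ to $y$, with $h(x_1)\le h(x_1')$. If the heights are equal, then $x_1=x_1'$ by the definition of $\cJ$. Suppose that $h(x_1)<h(x_1')$. The first chain provides an open path from $x_1$ to $y$ in $E_{[h(x_1),h(y))}$. Stop it at its first vertex $v$ of height at least $h(x_1')$. The stopped path lies in $E_{[h(x_1),h(x_1'))}$, so $v$ belongs to the cluster of $x$ in $E_{[h(x),h(x_1'))}$, and $\cJ(x,x_1')$ forces $v=x_1'$. Thus $x_1$ is a break point for $(x,x_1')$, contrary to $\cI(x,x_1')$. Hence $x_1=x_1'$, and the chains agree by induction.

A chain connects $x$ to $y$, so the inequalities between kernels follow. Finally, $\sum_{k\ge1}|I|^k\le|T_p|<\infty$.
\end{proof}

\begin{lem}\label{lem:J}
We have $\gn J\le C$.
\end{lem}
\begin{proof}
Take $F$ and $m$ from Lemma~\ref{lem:spread} with $\eps=1/2$, and suppose that $F(x,y)>0$. With probability at least $p_0^m(1-p_t)^{d(m+1)}>0$, the path given by that lemma is open and all other edges touching it are closed. Then $\cJ(x,y)$ holds. The chain from $x$ to $y$ consists of vertices of the path, so it has at most $m$ steps. Hence $\sum_{k=1}^mI^k\ge cF$.

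Let $\bar I:=(\mathrm{Id}+I)/2$. Then $\gn{\bar I}\le|\bar I|\le1$, and $\bar I^m\ge c_1F$ for a constant $c_1>0$. Since $F=F^{(r)}$, we have $\gn F=\|F\|\le|F|/2$, and therefore
\[
\gn{\bar I^m}\le|\bar I^m-c_1F|+c_1\gn F\le1-\tfrac12c_1|F| .
\]
It follows that $\sum_{n\ge0}\gn{\bar I^n}\le2m/(c_1|F|)$. As $\sum_{n\ge k}\binom nk2^{-n}=2$, we have $\sum_{n\ge0}\bar I^n=2\sum_{k\ge0}I^k\ge J$.
\end{proof}

We now remove the requirement of a single exit. Let $B(x,y)$ be the probability that $x\lr y$ in $V_{[h(x),h(y)]}$, with $B(x,y):=0$ when $h(y)<h(x)$.

\begin{lem}\label{lem:B}
We have $\gn B\le C$.
\end{lem}
\begin{proof}
For $h(x)<h(y)$, let $N(x,y)$ be the number of vertices of height at least $h(y)$ in the cluster of $x$ in $E_{[h(x),h(y))}$. Define
\[
S(x,y):=\pr_p\bigl(x\lr y\text{ in }E_{[h(x),h(y))}\bigr),\qquad
S'(x,y):=\E_p\bigl[N(x,y);\,x\lr y\text{ in }E_{[h(x),h(y))}\bigr],
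\]
and let both kernels vanish when $h(x)\ge h(y)$. If $y'$ is an upper neighbor of $y$, then $pB(x,y)\le S(x,y')$ by Harris' inequality. Thus $pB\le S\Lambda^*$ and $\gn B\le C\gn S$.

Fix $M\in\bN$. Condition on the edges of $E_{[h(x),h(y))}$, and suppose that they connect $x$ to $y$ and that $N(x,y)\le M$. Consider the edges of height at least $h(y)$ that touch $y'$ or one of the vertices counted by $N(x,y)$. With probability at least $p_0(1-p_t)^{d(M+1)}$, the edge $yy'$ is the only open one among them. In that case the cluster of $x$ in $E_{[h(x),h(y'))}$ is the previous cluster together with $y'$, so $\cJ(x,y')$ holds. By Markov's inequality for the case $N(x,y)>M$, we obtain
\begin{equation}\label{eq:thin}
S\le C_MJ\Lambda^*+M^{-1}S',
\end{equation}
where $C_M$ does not depend on $p$.

To bound $S'(x,y)$, write $\sigma$ for connection probabilities in $E_{[h(x),h(y))}$. By \eqref{eq:tree},
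\[
S'(x,y)\le\sum_z\sigma(x,z)\,\sigma(z,y)\,\nu(h(y)-h(z)).
\]
Here $\sigma(z,y)\le H_\ell(y,z)$, and $\nu(t)\le Ce^{-t/4}$ by \eqref{eq:nu} and Proposition~\ref{prop:half}. Splitting a simple path from $x$ to $z$ at a highest vertex $v$ gives
\[
\sigma(x,z)\le\sum_{v:\,h(v)<h(y)+\ell}B(x,v)H_\ell(v,z).
\]
For such $v$ we have $e^{-(h(y)-h(z))/4}\le e^{\ell/8}e^{(h(z)-h(v))/8}e^{(h(z)-h(y))/8}$. Hence
\[
S'\le CB\widetilde H\widetilde H^*,\qquad\text{where }\widetilde H(v,z):=H_\ell(v,z)e^{(h(z)-h(v))/8}.
\]
By Proposition~\ref{prop:half}, $\gn{\widetilde H}\le|H_\ell|_{5/8}\le C$. Thus $\gn{S'}\le C\gn B$.

Combining this with \eqref{eq:thin} and Lemma~\ref{lem:J} gives $\gn B\le CC_M+CM^{-1}\gn B$, with $C$ independent of $M$. Since $\gn B\le|T_p|<\infty$, the lemma follows on taking $M\ge2C$.
\end{proof}

\begin{prop}\label{prop:gap}
We have $p_t<\ptwo$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:B} and monotone convergence, the series $\gn B$ converges at $p=p_t$. Let $B_R:=\sum_{t>R}B^{(t)}$, and fix $R>0$ so large that $\gn{B_R}\gn B\le1/2$ at $p_t$. By monotonicity this holds for all $p<p_t$ as well.

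Let $Q(x,y)$ be the probability that $x\lr y$ in $V_{(-\infty,h(x)]}$. Splitting a simple path at a highest vertex gives $T_p\le Q^*Q$. Let $Q_R(x,y):=Q(x,y)\one\{h(y)\ge h(x)-R\}$. Since $Q\le H_\ell$, Proposition~\ref{prop:half} gives $\gn{Q_R}\le e^{R/2}|H_\ell|_1\le C$.

Suppose that $h(y)<h(x)-R$, and consider a simple open path from $x$ to $y$ in $V_{(-\infty,h(x)]}$. Let $z$ be a lowest vertex of the path, and let $v$ be a highest vertex of the part from $z$ to $y$. The three resulting pieces are edge-disjoint, and they witness the events defining $B(z,x)$, $B(z,v)$ and $Q(v,y)$. Moreover, $h(x)-h(z)>R$. By the BK inequality,
\[
Q\le Q_R+B_R^*BQ .
\]
For $p<p_t$ we have $\gn Q\le|T_p|<\infty$, so $\gn Q\le2\gn{Q_R}\le C$. Hence $\|T_p\|\le C$ on $[p_0,p_t)$, and $\|T_{p_t}\|<\infty$ by monotone convergence.

Finally, let $\mathrm{Adj}$ be the adjacency kernel of $G$. For $p'>p$, sprinkling and the BK inequality give \cite[Lemma 2.4]{Hut19a}
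\[
T_{p'}\le\sum_{k\ge0}\Bigl(\frac{p'-p}{1-p}\,T_p\,\mathrm{Adj}\Bigr)^kT_p .
\]
For $p=p_t<1$ and $p'$ sufficiently close to $p_t$, the series converges in norm.
\end{proof}

\section{Characterization of the heavy-cluster nonuniqueness phase}\label{sec:char}

It remains to show that $p_h=p_t$. We first check that slabs are uniformly subcritical below $p_h$. Slabs need not be quasi-transitive, so we include the argument.

\begin{lem}\label{lem:slab}
Let $p<p_h$ and $R>0$. The expected size at parameter $p$ of the cluster of $z$ in $V_{[t,t+R)}$ is bounded uniformly in $t\in\bR$ and $z\in V_{[t,t+R)}$.
\end{lem}
\begin{proof}
Fix $p'\in(p,p_h)$. A light cluster has finitely many vertices in $V_{[-R,R]}$. So the $\pr_{p'}$-probability $\eps_n$ that $o$ is connected in $V_{[-R,R]}$ to the complement of $\Ball(o,n)$ tends to $0$.

Work in the graph induced by $V_{[t,t+R)}$. For a finite set $A\ni z$ of its vertices, put
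\[
\psi_q(z,A):=q\sum_{x\in A,\ y\notin A,\ x\sim y}\pr_q(z\lr x\text{ in }A).
\]
Let $g(q)$ be the $\pr_q$-probability that $z$ is connected to the complement of $\Ball(z,n)$. The inequality of \cite[Section 1]{DCT16}, which holds on any locally finite graph, gives
\[
g'(q)\ge(1-g(q))\min_{z\in A\subseteq\Ball(z,n)}\psi_q(z,A).
\]
On $[p,p']$ we have $g\le\eps_n$, and $\psi_q$ is increasing in $q$. So there is an $n$, independent of $t$ and $z$, such that $\psi_p(z,A)\le1/2$ for some $A\subseteq\Ball(z,n)$ containing $z$.

For a finite subset $Y$ of the slab, let $\chi_Y$ be the maximum over $z\in Y$ of the expected size of the cluster of $z$ in $Y$. Splitting paths at their first exit from $A$ and using the BK inequality gives $\chi_Y\le|\Ball(o,n)|+\chi_Y/2$. Now let $Y$ exhaust the slab.
\end{proof}

\begin{prop}\label{prop:ph}
We have $p_h=p_t$.
\end{prop}
\begin{proof}
Suppose that $p_t<p_h$. By Proposition~\ref{prop:gap} we can fix $p_t<p_1<p_2<\min\{p_h,\ptwo\}$. Let $\rho:=r_0\ell$, with $r_0$ from Lemma~\ref{lem:spread}, and let $R\ge3\rho$. In this proof, constants depend neither on $R$ nor on $p\in[p_1,p_2]$.

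Let $\xi$ be uniform on $[0,R)$, and partition $V$ into the slabs $V_{[kR-\xi,(k+1)R-\xi)}$, $k\in\mathbb Z$. The law of this partition is $\Gamma$-invariant. Delete all edges between different slabs. In the rest of the proof, $\lr$ refers to percolation on the remaining graph, and $\sigma(x,y)$ is the connection probability given $\xi$. Define
\[
\phi(x):=\sum_a\sigma(x,a)e^{(h(a)-h(x))/2},\qquad\chi_R(p):=\E\phi(o),\qquad\Phi:=\E[\phi(o)^2].
\]
For each $R$, the function $\phi$ is bounded by Lemma~\ref{lem:slab}. The value $\phi(x)$ is a function of the \textbf{position} $(h(x)+\xi)\bmod R$, which is uniform on $[0,R)$. In particular, $\E[\phi(y)\phi(z)]\le\Phi$ for all $y,z$. We will show that
\begin{equation}\label{eq:diff}
\chi_R'(p)\ge c\,\chi_R(p)^2\qquad\text{for a.e.\ }p\in[p_1,p_2].
\end{equation}

\textbf{Step 1: the boundary of a slab.} If two vertices of one slab are joined by $r_0$ steps to upper neighbors, then by Harris' inequality their values of $\phi$ differ by a factor of at most $p_1^{-r_0}e^{\rho/2}$. So the values of $\phi$ at positions in $[0,\rho)$ and $[R-\rho,R)$ are comparable to those at positions in $[\rho,2\rho)$ and $[R-2\rho,R-\rho)$, respectively. Hence there is $c_0>0$ with
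\begin{equation}\label{eq:bulk}
\E\bigl[\phi(o)^2;\ \rho\le\xi<R-\rho\bigr]\ge c_0\Phi .
\end{equation}

\textbf{Step 2: a small triangle.} Write $T:=T_{p_2}$. For $v$ of height $0$ let $f_v(y):=T(v,y)e^{h(y)/2}$. By the Mass Transport Principle,
\[
\|f_v\|_2^2=\sum_yT(o,y)^2\w(y)=\sum_yT(o,y)^2\le\|T\|^2 .
\]
For each $y$ we have $T(\cdot,y)\in\ell^2(V)$, so $f_v(y)\to0$ as $v$ leaves every finite set. Thus $f_v\to0$ weakly. By Lemma~\ref{lem:spread}(1), we can fix a vertex $v\ne o$ of height $0$ and a simple path $\eta$ from $o$ to $v$ in $V_{[-\rho,\rho]}$ such that
\begin{equation}\label{eq:tri}
\langle f_o,Tf_v\rangle\le c_0/2 .
\end{equation}
The path $\eta$ lies in one slab whenever $\rho\le\xi<R-\rho$.

\textbf{Step 3: pivotal edges.} Let $\Pi(a,b)$ be the expected number of edges that are pivotal for $a\lr b$, averaged over $\xi$. This is a kernel. Russo's formula and Fatou's lemma give $\chi_R'(p)\ge|\Pi|$ wherever the increasing function $\chi_R$ is differentiable.

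For a $\Gamma$-translate $\zeta$ of $\eta$, with initial vertex $\zeta^-$ and final vertex $\zeta^+$, let $\Theta(a,\zeta,b)$ be the probability, averaged over $\xi$, that $\zeta$ lies in one slab and that $a\lr\zeta^-$, $\zeta^+\lr b$ and $\zeta^-\not\lr\zeta^+$. On this event, open the edges of $\zeta$ one at a time. At some stage the next edge is pivotal for $a\lr b$. Opening at most $|\eta|$ prescribed edges changes probabilities by a factor of at most $p_1^{-|\eta|}$, and each edge lies on boundedly many translates of $\eta$. Therefore $\Pi(a,b)\ge c\sum_\zeta\Theta(a,\zeta,b)$. Consider the kernel
\[
f(a,u):=\sum_{\zeta:\,\zeta^-=u}\ \sum_b\Theta(a,\zeta,b)e^{(h(b)-h(u))/2}.
\]
By \eqref{eq:mtp},
\begin{equation}\label{eq:piv}
|\Pi|\ge c|f|=c|f^*|\ge c\sum_{a,b}\Theta(a,\eta,b)e^{(h(a)+h(b))/2}.
\end{equation}

\textbf{Step 4: proof of \eqref{eq:diff}.} Fix $\xi$ and condition on the cluster $K$ of $o$. By the BK inequality, the conditional probability that $v\notin K$ and $v\lr b$ is at least $\sigma(v,b)-\sum_{z\in K}\sigma(v,z)\sigma(z,b)$. Multiply by $\one\{a\in K\}$, take expectations, and use \eqref{eq:tree} to obtain
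\[
\pr_p(a\lr o,\ v\lr b,\ o\not\lr v\mid\xi)\ge\sigma(o,a)\sigma(v,b)-\sum_{y,z}\sigma(o,y)\sigma(y,a)\sigma(y,z)\sigma(v,z)\sigma(z,b).
\]
Multiply by $e^{(h(a)+h(b))/2}$ and sum over $a$ and $b$. Since $\phi(v)=\phi(o)$ and $\sigma\le T$, the result is at least
\[
\phi(o)^2-\sum_{y,z}f_o(y)T(y,z)f_v(z)\,\phi(y)\phi(z).
\]
Now integrate over $\rho\le\xi<R-\rho$. By \eqref{eq:bulk}, \eqref{eq:tri} and \eqref{eq:piv},
\[
|\Pi|\ge c\bigl(c_0-\langle f_o,Tf_v\rangle\bigr)\Phi\ge\tfrac12cc_0\,\chi_R(p)^2 .
\]
This proves \eqref{eq:diff}.

The function $-1/\chi_R$ is increasing and negative on $[p_1,p_2]$, so \eqref{eq:diff} gives $1/\chi_R(p_1)\ge c(p_2-p_1)$. As $R\to\infty$, any fixed ball lies in one slab with probability tending to $1$. Hence $|T_{p_1}|\le\liminf_R\chi_R(p_1)<\infty$, which contradicts $p_1>p_t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Propositions~\ref{prop:gap} and~\ref{prop:ph} with the inequality $\ptwo\le p_u$. The last assertion is then Lemma~\ref{lem:height}.
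\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forest}]
If $\Gamma$ is amenable, then $p_h=p_u$, as recalled after Conjecture~\ref{conj}, and $\fW_{0+}=\fmsf$ a.s.\ by \eqref{eq:CCT}. If $\Gamma$ is nonamenable, then $p_h<p_u$ by Theorem~\ref{thm:main}, so by \eqref{eq:CCT} the two forests differ with positive probability. This event is $\Gamma$-invariant and the labels are ergodic, so it has probability one. The remaining inclusions are \cite[Theorem 3.2]{CCT26}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prod}]
The group $\Gamma$ is transitive and nonunimodular. It contains $\Aut(\bT_k)$ as a closed subgroup, so it is nonamenable for $k\ge3$. Theorems~\ref{thm:main} and~\ref{thm:forest} give $p_h<p_u$ and $\fW_{0+}\ne\fmsf$ a.s. By \cite[Theorem 3.9]{CCT26}, for every $k\ge2$ we have $\mathrm{FMaxSF}=\mathrm{WMaxSF}$ a.s.\ and, for each $\beta>0$, $\fF_\beta=\fW_\beta$ a.s. The limit of $\fF_\beta$ is therefore $\fW_{0+}$, as in \cite[Observation 3.6]{CCT26}.
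\end{proof}

\begin{thebibliography}{BLPS99}

\bibitem[AN84]{AN84} M.~Aizenman and C.~M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Statist. Phys.} 36:107--143, 1984.

\bibitem[Ant26]{Ant26} Anthropic. $\theta(p_c)=0$ for Bernoulli bond percolation on $\mathbb Z^d$ in all dimensions $d\ge2$, in Lean 4/Mathlib. \texttt{github.com/anthropics/formal-math}, 2026.

\bibitem[BLPS99]{BLPS99} I.~Benjamini, R.~Lyons, Y.~Peres, and O.~Schramm. Group-invariant percolation on graphs. \emph{Geom. Funct. Anal.} 9:29--66, 1999.

\bibitem[BR26]{BR26} A.~Blanc-Renaudie. Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$. arXiv:2610.10502, 2026.

\bibitem[CCC91]{CCC91} M.~Campanino, J.~T. Chayes, and L.~Chayes. Gaussian fluctuations of connectivities in the subcritical regime of percolation. \emph{Probab. Theory Related Fields} 88:269--341, 1991.

\bibitem[CCT26]{CCT26} S.~Chatterjee, Y.~Chen, and G.~Terlov. $\beta$-Skewed maximal spanning forests. arXiv:2609.11845, 2026.

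\bibitem[CTT22]{CTT22} R.~Chen, G.~Terlov, and A.~Tserunyan. Nonamenable subforests of multi-ended quasi-pmp graphs. arXiv:2211.07908, 2022.

\bibitem[DCT16]{DCT16} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343:725--745, 2016.

\bibitem[Gou26]{Gou26} J.-B. Gou\'er\'e. On the proof of the Kozma--Nitzan conjecture. arXiv:2610.30063, 2026.

\bibitem[Gri99]{Gri99} G.~Grimmett. \emph{Percolation}. Second edition, Springer, 1999.

\bibitem[HPS99]{HPS99} O.~H\"aggstr\"om, Y.~Peres, and R.~H. Schonmann. Percolation on transitive graphs as a coalescent process: relentless merging followed by simultaneous uniqueness. In \emph{Perplexing Problems in Probability}, pages 69--90. Birkh\"auser, 1999.

\bibitem[HW62]{HW62} J.~M. Hammersley and D.~J.~A. Welsh. Further results on the rate of convergence to the connective constant of the hypercubical lattice. \emph{Quart. J. Math.} 13:108--110, 1962.

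\bibitem[Hut19a]{Hut19a} T.~Hutchcroft. Percolation on hyperbolic graphs. \emph{Geom. Funct. Anal.} 29:766--810, 2019.

\bibitem[Hut19b]{Hut19b} T.~Hutchcroft. Self-avoiding walk on nonunimodular transitive graphs. \emph{Ann. Probab.} 47:2801--2829, 2019.

\bibitem[Hut20]{Hut20} T.~Hutchcroft. Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs. \emph{J. Amer. Math. Soc.} 33:1101--1165, 2020.

\bibitem[HP24]{HP24} T.~Hutchcroft and M.~Pan. Dimension jump at the uniqueness threshold for percolation in $\infty+d$ dimensions. arXiv:2412.15895, 2024.

\bibitem[JLS26]{JLS26} J.~Jiang, S.~Lang, and Y.~Sun. A connection inequality for the random-cluster model. arXiv:2610.26419, 2026.

\bibitem[Kes63]{Kes63} H.~Kesten. On the number of self-avoiding walks. \emph{J. Math. Phys.} 4:960--969, 1963.

\bibitem[KN24]{KN24} G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397, 2024.

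\bibitem[LP16]{LP16} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem[LPS06]{LPS06} R.~Lyons, Y.~Peres, and O.~Schramm. Minimal spanning forests. \emph{Ann. Probab.} 34:1665--1692, 2006.

\bibitem[OAI26a]{OAIa} OpenAI. Critical bond and site percolation on the cubic lattice. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[OAI26b]{OAIb} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[SW90]{SW90} P.~M. Soardi and W.~Woess. Amenability, unimodularity, and the spectral radius of random walks on infinite graphs. \emph{Math. Z.} 205:471--486, 1990.

\bibitem[TT25]{TT25} G.~Terlov and \'A.~Tim\'ar. Weighted-amenability and percolation. arXiv:2502.02560, 2025.

\bibitem[Tim06]{Tim06} \'A.~Tim\'ar. Percolation on nonunimodular transitive graphs. \emph{Ann. Probab.} 34:2344--2364, 2006.

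\end{thebibliography}
\end{document}
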